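# The average size of the 2-Selmer group of hyperelliptic Jacobians over a pointless conic

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hyperelliptic curve of odd genus over $\mathbb Q$ need not have an equation $y^2=f(x)$, since it may be a double cover of a conic with no rational point. For every such conic and every odd genus $g\ge3$, we prove that the average size of the 2-Selmer group of the Jacobian is at most $3$, the value predicted by the model of Poonen and Rains. We also show that a positive proportion of these Jacobians have trivial Mordell–Weil group.

## 1. Introduction

### 1.1. Statements of main results

Fix a smooth conic $Q\colon q=0$ over $\mathbb Q$ with $Q(\mathbb Q)=\varnothing$ and an odd integer $g\ge3$. Put $d=g+1$ and $n=2d$. Let $B=H^0(Q,\mathcal O(d))$, which has dimension $n+1$, and let $B(\mathbb Z)$ be the image of the integral ternary forms of degree $d$. If the discriminant $\Delta(F)$ of $F\in B(\mathbb Z)$ is nonzero, then
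$$C_F\colon\quad q(x,y,z)=0,\qquad w^2=F(x,y,z)$$
is a smooth curve of genus $g$. Every genus-$g$ double cover of $Q$ has this form. We write $J_F$ for the Jacobian, and we order the curves by $\|F\|$ for any fixed norm on $B(\mathbb R)$.

**Theorem 1.1.** *The average size of $\mathrm{Sel}_2(J_F)$ is at most $3$, in the sense of the limit superior.*

Since $2r\le 2^r$, we obtain:

**Corollary 1.2.** *The average rank of $J_F(\mathbb Q)$ is at most $3/2$.*

Our second result determines the Mordell–Weil group for many of these curves.

**Theorem 1.3.** *The set of $F$ with $\mathrm{Sel}_2(J_F)=0$ and $J_F(\mathbb Q)=0$ has positive lower density. For such $F$, every closed point of $C_F$ has degree divisible by $4$, and every closed point of degree at most $2g$ is the preimage of a closed point of $Q$.*

Its proof requires the following tail estimate for the squarefree sieve.

**Theorem 1.4.** *The upper density of the set of $F$ with $\ell^2\mid\Delta(F)$ for some prime $\ell>M$ tends to $0$ as $M\to\infty$.*

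The averages of this kind in the literature concern double covers of $\mathbb P^1$. Bhargava and Shankar [BS] treated elliptic curves, Bhargava and Gross [BG] curves with a rational Weierstrass point, and Shankar and Wang [SW] curves with a rational non-Weierstrass point; see [BSW3] for global fields. Bhargava, Shankar, and Swaminathan [BSS] proved the bound $6$ for locally soluble curves $y^2=f(x)$ of genus one and announced it in every genus. Smith [Sm] treats quadratic twists of a fixed curve. For $\mathbb P^1$, Theorem 1.4 is due to Bhargava, Shankar, and Wang [BSW1, BSW2].

Over a splitting field of $Q$, our curves form a set of density zero among the curves $y^2=f(x)$, so averages over the latter say nothing about them. As far as we know, no bound on their average rank was previously known. The model of Poonen and Rains [PR] predicts equality in Theorem 1.1. We prove only the upper bound, and the conic is fixed throughout.

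### 1.2. Background on double covers of conics and their Selmer groups

The geometric fibers of $C_F\to Q$ define a Galois-invariant divisor class $h$ of degree $2$, and $2h$ is the class of a line section. Let $M_F$ be the Galois module of $\mu_2$-valued functions on the $n$ zeros of $F$, and let $N\colon M_F\to\mu_2$ be the product. There are exact sequences
$$0\to\mu_2\to M_F^{N=1}\to J_F[2]\to0,\qquad 0\to J_F[2]\to M_F/\mu_2\to\mu_2\to0, \tag{1}$$
which are dual under the Weil pairing (see [PS]). Let $w_F\in H^1(\mathbb Q,J_F[2])$ be the class of the second. Sending a set $I$ of Weierstrass points of odd size to $\sum_{P\in I}P-\frac{|I|-1}2h$ shows that $w_F$ maps to the class of $\mathrm{Pic}^1_{C_F}$ in $H^1(\mathbb Q,J_F)$.

Let $L_v(F)$ be the image of $J_F(\mathbb Q_v)/2J_F(\mathbb Q_v)$ in $H^1(\mathbb Q_v,J_F[2])$. It varies locally constantly with $F$, and
$$|L_v(F)|/|J_F[2](\mathbb Q_v)|=|2|_v^{-g}. \tag{2}$$
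The group $\mathrm{Sel}_2(J_F)$ consists of the global classes that lie in $L_v(F)$ for all $v$.

### 1.3. Summary of the proof

Selmer elements for $y^2=f(x)$ are usually encoded by pencils of symmetric matrices with determinant $f$. A pencil is parametrized by $\mathbb P^1$, so this is not possible here. We use instead the cone $\hat X$ over the Lagrangian Grassmannian $\mathrm{LG}(n,2n)$. The group $\mathrm{PSO}_n$ acts on it with a binary $n$-ic form as invariant. The whole construction is $\mathrm{PGL}_2$-equivariant, and can therefore be twisted by $Q$ (§§2–3).

In §4 we count integral points on $\hat X$. Mixing handles the main body of the fundamental domain, and a count on Schubert cells handles the cusp. Infinitely many inner forms of $\mathrm{PSO}_n$ may occur, and we reduce to finitely many by a sieve that uses the lines on the Grassmannian.

The constant arises in §5 as $3=1+4\cdot\frac12$. Here $1$ is the trivial class, $4$ is the Tamagawa number of $\mathrm{PSO}_n$, and $\frac12$ comes from a reciprocity law, which is a nontrivial constraint because $Q$ is pointless. In §6 we prove Theorem 1.4 and lower Selmer ranks by quadratic twisting.

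The letters $c,C$ in estimates denote positive constants that may change from line to line.

## 2. Algebraic preliminaries

### 2.1. The action of $\mathrm{PSO}_n$ on the Lagrangian Grassmannian

We first work over $\mathbb Z[1/n!]$. Let $E$ be the symplectic plane with basis $e_1,e_2$. Let $U_0=\mathrm{Sym}^gE$, and give $V=U_0\oplus U_0^\vee$ the hyperbolic symmetric form. Then $W=E\otimes V$ is symplectic of rank $2n$. Let $X$ be its Lagrangian Grassmannian and $\hat X\subset\wedge^nW$ the affine cone. A nonzero $x\in\hat X$ determines a Lagrangian $\Lambda_x$.

The group $G=\mathrm{SO}(V)/\mu_2$ acts on $\hat X$ and preserves the linear map
$$\pi\colon\hat X\to\mathrm{Sym}^nE,\qquad \pi(x)(\lambda)=\wedge^n(\lambda\otimes1)\,x\quad(\lambda\in E^\vee).$$
Suppose the leading coefficient $f_0$ of $\pi(x)$ is nonzero. Then $\Lambda_x=\{e_1\otimes v-e_2\otimes Av\}$ for a self-adjoint operator $A$, and
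$$\pi(x)=f_0\det(e_1-e_2A). \tag{3}$$
The coordinates of $x$ are $f_0$ times the minors of $A$. So $x$ is integral exactly when $f_0$ is integral and each $k\times k$ minor of $f_0A$ is divisible by $f_0^{k-1}$. For $n=4$, such matrices were introduced and counted in [BSS], where they are called *special*.

Let $\mathcal U_x$ be the scheme of maximal isotropic subspaces $U\subset V$ with $\dim\Lambda_x\cap(E\otimes U)=d-1$. These are the subspaces that define the distinguished orbits of [BG, SW].

**Lemma 2.1.** *Over an algebraically closed field of characteristic $0$, suppose that $F=\pi(x)$ is separable.*

(a) *$G$ is transitive on $\pi^{-1}(F)$. The stabilizers of $\Lambda_x$ in $\mathrm O(V)$ and of $x$ in $G$ are canonically $M_F$ and $J_F[2]$.*

(b) *If $U\neq0$ is isotropic, then $\Lambda_x\cap(E\otimes U)$ contains no nonzero pure tensor and has dimension less than $\dim U$.*

(c) *$\mathcal U_x$ is a torsor under $M_F/\mu_2$.*

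*Proof.* After changing the basis of $E$, we may use (3). The operator $A$ has distinct eigenvalues $\theta_j$, and hence an orthonormal eigenbasis. This gives (a). The identification is canonical because the eigenline attached to a zero $\lambda$ of $F$ is the orthogonal complement of $(\lambda\otimes1)\Lambda_x$.

We have $\Lambda_x\cap(E\otimes U)\simeq U\cap A^{-1}U$, and pure tensors correspond to eigenvectors in $U$. No eigenvector is isotropic, so no nonzero subspace of $U$ is $A$-stable. This gives (b).

For $U\in\mathcal U_x$, it follows that $U\cap A^{-1}U\cap\dots\cap A^{-k}U$ has codimension exactly $k$ in $U$ for $k\le d$. Thus $U=\langle e,Ae,\dots,A^ge\rangle$ for a unique line $\langle e\rangle$. Such a span is isotropic if and only if $(e,A^ie)=0$ for $0\le i\le n-2$. This says that the squared coordinates of $e$ in the eigenbasis are proportional to $1/f'(\theta_j)$, where $f$ is the characteristic polynomial. This gives (c). $\square$

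### 2.2. An equivariant section

Let $\mathrm{SL}_2$ act on $W$ through both $E$ and $V$. Since $g$ is odd, this action factors through $\mathrm{PGL}_2$. It normalizes $G$, and $\pi$ is equivariant.

**Lemma 2.2.** *There is a $\mathrm{PGL}_2$-equivariant polynomial section $\sigma$ of $\pi$ such that $U_0\in\mathcal U_{\sigma(F)}$ for all $F$.*

*Proof.* Write $W=(E\otimes U_0)\oplus(E\otimes U_0)^\vee$. Let $m\colon E\otimes U_0\to\mathrm{Sym}^dE$ be multiplication. Its kernel $K$ has rank $d-1$. For a symmetric tensor $b\in(\mathrm{Sym}^dE)^{\otimes2}$, the space
$$\Lambda_b=\{(z,m^\vee\psi):\psi\in(\mathrm{Sym}^dE)^\vee,\ m(z)=b(\psi)\}$$
is Lagrangian and meets $E\otimes U_0$ in $K$. It is an extension of $(\mathrm{Sym}^dE)^\vee$ by $K$, so it has a Plücker vector $x_b$ that is polynomial and equivariant in $b$.

For $\lambda=e_1^*$, the map $\lambda\otimes1\colon\Lambda_b\to V$ is block triangular. It sends $K$ isomorphically onto the forms in $U_0$ that vanish at $\lambda$. Its $U_0^\vee$-component sends $\psi$ to $\pm\psi(e_2\,\cdot)$, which is a surjection with kernel spanned by the evaluation $\mathrm{ev}_\lambda$. The remaining $1\times1$ block is $b(\mathrm{ev}_\lambda,\mathrm{ev}_\lambda)$. By equivariance, $\pi(x_b)$ is a fixed unit times the image of $b$ in $\mathrm{Sym}^nE$. Now use the equivariant splitting of $(\mathrm{Sym}^dE)^{\otimes2}\to\mathrm{Sym}^nE$. $\square$

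## 3. Parametrization of 2-Selmer groups

### 3.1. Construction of rational orbits

From now on, $W,X,\hat X,G,\pi,\sigma$, and $\mathrm{SO}(V)$ denote the twists of the above objects by the $\mathrm{PGL}_2$-torsor attached to $Q$. The twist of $\mathrm{Sym}^nE$ is $B$. The space $W$ remains a symplectic $\mathbb Q$-vector space, so $X$ is still the split Lagrangian Grassmannian. The spaces $E$ and $V$ exist only geometrically, but their Grassmannians descend to $\mathbb Q$.

A cocycle $\eta$ with values in $G$ gives further twists $G_\eta$, $X_\eta$, and $\pi\colon\hat X_\eta\to B$. Here $X_\eta$ is a flag variety for an inner form $H_\eta$ of $\mathrm{Sp}_{2n}$.

Let $k\supset\mathbb Q$ be a field and let $F\in B(k)$ be separable. The stabilizer of $\sigma(F)$ gives a map $H^1(k,J_F[2])\to H^1(k,G)$, which we write as $\xi\mapsto\eta(\xi)$. Let $\beta\colon H^1(k,G)\to\mathrm{Br}(k)[2]$ be the coboundary for $\mathrm{SO}(V)\to G$.

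**Lemma 3.1.**

(a) *The $G_\eta(k)$-orbits on $\hat X_\eta(k)$ above $F$ are in bijection with the classes $\xi$ such that $\eta(\xi)=[\eta]$. The stabilizers are isomorphic to $J_F[2](k)$.*

(b) *If $x$ has class $\xi$ and $\mathcal U_x(k)\ne\varnothing$, then $\xi\in\{0,w_F\}$.*

(c) *We have $\beta(\eta(\xi))=\xi\cup w_F$.*

*Proof.* Part (a) follows from Lemma 2.1(a) by twisting [Se1, I.5]. The torsor $\mathcal U_{\sigma(F)}$ is trivial, so the class of $\mathcal U_x$ is the image of $\xi$ in $H^1(k,M_F/\mu_2)$. This gives (b). Finally, $\beta(\eta(\xi))$ is the coboundary of $\xi$ for the first sequence in (1). That coboundary is cup product with the class of the dual sequence. $\square$

Fix a place $v_0$ with $Q(\mathbb Q_{v_0})=\varnothing$.

**Lemma 3.2.** *For every separable $F\in B(\mathbb Q_{v_0})$, the character $\xi\mapsto\xi\cup w_F$ of $L_{v_0}(F)$ is nontrivial. Moreover, $w_F\notin L_{v_0}(F)$.*

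*Proof.* By Tate local duality, it suffices to show that $\mathrm{Pic}^1_{C_F}(\mathbb Q_{v_0})$ is empty. Suppose it has a point, with Brauer obstruction $\alpha$. The curve has a divisor of degree $4$, so $4\alpha=0$.

Adding $k$ line sections does not change $\alpha$. For large $k$ it gives a class with $h^0=4k+2-g$, which is odd. The associated linear system is a Severi–Brauer variety of class $\alpha$, so this odd number kills $\alpha$. Hence $\alpha=0$, and $C_F$ has a divisor of odd degree. Then so does $Q$, which forces $Q(\mathbb Q_{v_0})\neq\varnothing$. $\square$

In particular, if $x$ represents a nonzero Selmer class, then $\mathcal U_x(\mathbb Q)=\varnothing$.

### 3.2. Construction of integral representatives

Fix a sufficiently large finite set $S_0\supset\{\infty,2,v_0\}$ of places. For $p\notin S_0$, the twists by $Q$ are isomorphic over $\mathbb Z_p$ to the objects of §2.

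Let $Y_0\subset B$ be the closed cone consisting of $0$ and the forms with at most $n-2$ distinct zeros. It has codimension $2$. Call $p\notin S_0$ *exceptional* for $F$ if $F\bmod p$ lies in $Y_0$, and let $r(F)$ be the product of the exceptional primes.

**Lemma 3.3.** *Suppose $p\notin S_0$ is not exceptional for the separable form $F\in B(\mathbb Z_p)$, and let $\xi\in L_p(F)$. Then $\eta(\xi)$ is trivial, and the orbit of $\xi$ meets $\hat X(\mathbb Z_p)$.*

*Proof.* The reduction of $F$ is not a constant times a square. By the Weil bound, we may choose coordinates in which $F=f_0f$, with $f$ monic and $f_0\in\mathbb Z_p^{\times2}$.

We use the following result of Shankar and Wang [SW, §§2.3–2.4]. Let $p$ be odd and let $f\in\mathbb Z_p[x]$ be monic and separable of even degree. Then every element of $J_f(\mathbb Q_p)/2J_f(\mathbb Q_p)$ has trivial image in $H^1(\mathbb Q_p,\mathrm{PSO}(V))$, and the corresponding orbit of self-adjoint operators contains an integral operator.

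Their base point is distinguished, so by Lemma 3.1(b) it differs from ours by $0$ or $w_F$. Both classes lie in $L_p(F)$, since $C_F(\mathbb Q_p)\neq\varnothing$. An integral operator gives an integral point of $\hat X$ through (3). $\square$

At exceptional primes we use only that the trivial class has the integral representative $\sigma(F)$.

**Lemma 3.4.** *The cone $\pi^{-1}(Y_0)$ has codimension at least $2$ in $\hat X$.*

*Proof.* Work geometrically, and consider the line in $X$ given by $A=\mathrm{diag}(1,\dots,n-1,t)$ for $t\in\mathbb P^1$. It misses $\pi^{-1}(Y_0)$. Since $\mathrm{Pic}\,X=\mathbb Z$, every nonzero effective divisor meets every line. $\square$

## 4. Counting integral points on the cone

In §§4.1–4.2, we fix $\eta$ with $X_\eta(\mathbb Q)\ne\varnothing$ and omit it from the notation.

The canonical bundle of $X$ is $\mathcal O(-n-1)$, so $\hat X\smallsetminus0$ has an $H$-invariant gauge form $dx$, homogeneous of degree $n+1$. A *test function* is a nonnegative constant times a product $\prod_v\phi_v$ on $\hat X(\mathbb A)$. Each $\phi_v$ is required to be nonnegative, continuous, and compactly supported. It is locally constant for finite $v$, and equal to $1_{\hat X(\mathbb Z_p)}$ for almost all $p$. The scalar $T>0$ acts only at the real place. We write $[H]=H(\mathbb Q)\backslash H(\mathbb A)$.

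### 4.1. Estimating the number of points in the main body

The following is a form of the theorem of Franke, Manin, and Tschinkel [FMT].

**Proposition 4.1.** *For every test function $\phi$, we have*
$$\lim_{T\to\infty}T^{-n-1}\sum_{0\neq x\in\hat X(\mathbb Q)}\phi(x/T)=\int_{\hat X(\mathbb A)}\phi\,dx.$$

*Proof.* The stabilizer $L$ in $H$ of a nonzero rational point $x_0$ is an extension of a form of $\mathrm{SL}_n$ by the unipotent radical of a parabolic. Thus $H$ and $L$ have Tamagawa number $1$. By the Hasse principle for simply connected groups [PlR, Theorems 6.4 and 6.6], rational and adelic $H$-orbits on $\hat X\smallsetminus0$ correspond bijectively.

Choose $a_T$ in the center of the real Levi subgroup with $a_T^{-1}x_0=Tx_0$. For $\psi\in C_c([H])$, unfolding gives
$$T^{-n-1}\int_{[H]}\psi(\gamma)\sum_x\phi(\gamma^{-1}x/T)\,d\gamma=\sum_{x_0}\int_{L(\mathbb A)\backslash H(\mathbb A)}\phi(\gamma^{-1}x_0)\int_{[L]}\psi(la_T\gamma)\,dl\,d\gamma,$$
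where $x_0$ runs over the finitely many rational orbits.

The group $L(\mathbb R)$ contains the horospherical subgroup expanded by $a_T$. By strong approximation and mixing, expanding translates of horospherical orbits equidistribute [KM, §2.2]. So the inner integral tends to $\int\psi$, and the right side tends to $\int\phi\int\psi$.

Finally, take $\psi\ge0$ supported in a small neighborhood of $1$. Apply this limit to the supremum and infimum of the translates of $\phi$ over that neighborhood, and shrink the neighborhood. $\square$

It follows that a lattice contains $O(Z^{n+1})$ nonzero points of $\hat X$ of norm at most $Z$, for all $Z>0$. By imposing congruence conditions [Se2, Theorem 3.6.2], it also follows that a thin subset contributes $o(Z^{n+1})$.

### 4.2. Bounding the number of points in the cusp

Let $\mathbb T$ be a maximal $\mathbb Q$-split torus of $G$. For $a\in\mathbb T(\mathbb R)^0$, let $\pm t_1,\dots,\pm t_d$ be the eigenvalues of $\log a$ on $V\otimes\mathbb C$, with $t_1\ge\dots\ge t_d\ge0$. Put
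$$\delta(a)=\exp\Bigl(2\sum_i(d-i)t_i\Bigr).$$
Let $U_a$ be the sum of the positive eigenspaces. It is a rational point of an isotropic Grassmannian and takes only finitely many values.

Fix a lattice $\mathcal M$ in the ambient space of $\hat X$, and set
$$\mathcal N(a,T)=\{x\in\hat X(\mathbb Q)\cap\mathcal M:\ \Delta(\pi(x))\neq0,\ \|a^{-1}x\|\le T\}.$$
Let $\mathcal N'(a,T)$ be the subset on which $U_a\notin\mathcal U_x$.

**Proposition 4.2.** *We have $\#\mathcal N'(a,T)\ll T^{n+1}\delta(a)e^{-2t_1}$.*

*Proof.* *Step 1: counting in a Schubert cell.* Fix a maximal $\mathbb Q$-split torus of $H$ whose Lie algebra contains that of $\mathbb T$. Among the finitely many minimal $\mathbb Q$-parabolics containing it, choose one for which $a$ is dominant, and let $N_0$ be its unipotent radical.

The Bruhat decomposition writes $X(\mathbb Q)$ as a finite union of cells $N_1(\mathbb Q)[x_1]$. Here $x_1$ is a rational weight vector and $N_1=N_0\cap\bar N$, where the vector group $\bar N$ is the unipotent radical opposite to the stabilizer of $[x_1]$. Let $y_1\ge\dots\ge y_n$ be the eigenvalues of $\log a$ on $\Lambda_{x_1}$, and put $\mu=\sum y_i$. The weights on $\bar N$ are $-(y_i+y_j)$ for $i\le j$. Those occurring in $N_1$ are nonnegative and the others are nonpositive.

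Put $\rho(u)=\|ux_1\|$. Since $\bar N$ is commutative, $\rho(uu')\asymp\rho(u)$ for bounded $u'$. The measure $\rho^{-n-1}du$ extends to a smooth density on $X(\mathbb R)$, and $1/\rho$ is the norm of a nonzero algebraic section. So the set $\{\rho>R\}$ has measure $O(R^{-\kappa})$ for some $0<\kappa<1$, and therefore
$$\mathrm{vol}\{u\in\bar N(\mathbb R):\rho(u)\le R\}\ll R^{n+1-\kappa}.$$
Thickening by a unit ball gives the same bound on the subspace $N_1(\mathbb R)$.

A point above the cell has the form $x=\tau ux_1$ with $\tau\in\mathbb Q^\times$ and $u\in N_1(\mathbb Q)$, and
$$\|a^{-1}x\|=|\tau|e^{-\mu}\rho(a^{-1}ua).$$
Let $\Gamma_1\subset N_1(\mathbb Q)$ be a lattice preserving $\mathcal M$. Each $\Gamma_1$-orbit with $|\tau|\asymp Z$ contains a point of norm $O(Z)$, so there are $O(Z^{n+1})$ such orbits. Conjugation by $a^{-1}$ keeps a fundamental domain for $\Gamma_1$ bounded. Hence each such orbit has
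$$\ll\exp\Bigl(\sum_{i\le j}(-y_i-y_j)_+\Bigr)\,(Te^\mu/Z)^{n+1-\kappa}$$
points in $\mathcal N(a,T)$. Summing over dyadic $Z\ll Te^\mu$, we find that the cell contributes
$$\ll T^{n+1}e^{\nu(y)},\qquad\text{where }\ \nu(y)=\sum_{i\le j}(y_i+y_j)_+. \tag{4}$$
If the cone over the cell has only $O(Z^{n+1-\kappa'})$ lattice points of norm at most $Z$, where $0<\kappa'<\kappa$, then the same sum gives
$$\ll T^{n+1}e^{\nu(y)}(Te^\mu)^{-\kappa'}. \tag{5}$$

*Step 2: bounding the exponent.* Let $V_{\ge t}$ be the sum of the eigenspaces with eigenvalue at least $t$. The group $N_0$ preserves $E\otimes V_{\geq t}$, so for $x$ above the cell,
$$\#\{i:y_i\ge t\}=\dim\Lambda_x\cap(E\otimes V_{\ge t}).$$
For $0<t\le t_1$, Lemma 2.1(b) bounds this by $\dim V_{\ge t}-1$. Since $\Lambda_{x_1}$ is Lagrangian, we then have $\#\{i:y_i\le-t\}\ge\dim V_{\ge t}+1$. Thus $y$ is bounded above termwise by
$$y^*=(t_2,\dots,t_d,-t_d,\dots,-t_2,-t_1,-t_1).$$
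Now $\nu(y^*)=2\sum_{i\ge2}(d-i+1)t_i$, so
$$\log\delta(a)-\nu(y)\ \ge\ 2\sum_{i\ge2}(t_1-t_i)\ \ge\ 2(t_1-t_d). \tag{6}$$

This suffices if $t_d=0$. If $t_d>0$ and $U_a\notin\mathcal U_x$, then at most $d-2$ of the $y_i$ are positive. The term $(2y_{d-1})_+$ then vanishes, whereas $(2y^*_{d-1})_+=2t_d$. So (6) improves by $2t_d$. $\square$

### 4.3. A geometric sieve on the Lagrangian Grassmannian

Here $\eta$ is trivial, so $X=\mathrm{LG}(n,2n)$. For a closed cone $Y$ defined over $\mathbb Q$ and an integral point $x\notin Y$, let $r_Y(x)$ be the product of the primes modulo which $x$ lies in $Y$. Note that $r_Y(x)\ll\|x\|^C$. We need the following analogue of the sieve of Ekedahl [Ek, Bh].

**Proposition 4.3.** *Let $Y\subsetneq\hat X$ be a closed cone.*

(a) *$Y$ has $O(T^{n+1-c})$ nonzero integral points of norm at most $T$.*

(b) *If $Y$ has codimension at least $2$, then for some $\epsilon>0$,*
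$$\sum_{x\in\hat X(\mathbb Z)\smallsetminus Y,\ \|x\|\le T}r_Y(x)^\epsilon\ll T^{n+1}.$$

*Proof.* By summing over multiples, it suffices to treat primitive points.

For $j\in\{n-1,n\}$, let $X_j$ be the variety of isotropic $j$-planes, and put $\iota=2n-j+1$. View $z\in X_j(\mathbb Q)$ as a primitive sublattice of $\mathbb Z^{2n}$, of covolume $\mathrm{ht}(z)$. Call $z$ *$K$-round* if $z^\vee$ has a basis of vectors of length at most $K\,\mathrm{ht}(z)^{-1/j}$ and $z^\perp/z$ has a basis of vectors of length at most $K$.

Thickening the points of $\mathrm{Sp}_{2n}(\mathbb Z)$ and computing volumes in Iwasawa coordinates gives three standard upper bounds.

- There are $O(T^\iota)$ points $z$ of height at most $T$.
- Of these, $O(K^{-c}T^\iota)$ are not $K$-round.
- There are $O(Z_-^nZ_+^3)$ isotropic flags $z_-\subset z_+$ of ranks $n-2$ and $n$ and heights at most $Z_-$ and $Z_+$.

*Step 1: lines.* By a *line* in $X_j$ we mean a set $\ell=\{z:z_-\subset z\subset z_+\}$, where $z_\pm$ has rank $j\pm1$. We require $z_+$ to be Lagrangian if $j=n-1$, and $z_+=z_-^\perp$ if $j=n$. Put $R_\ell=T^2/(\mathrm{ht}(z_-)\mathrm{ht}(z_+))$.

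Rational points of $\ell$ correspond to primitive vectors of the rank-two lattice $z_+/z_-$, up to sign. So the number of points of height at most $T$ with a given reduction modulo $m$ is $O(1+R_\ell/m)$.

Let $\mathcal L$ be the set of lines with $\mathrm{ht}(z_-)\ll KT^{1-1/j}$ and, if $j=n-1$, with $\mathrm{ht}(z_+)\ll KT$. The bounds above give
$$\#\mathcal L\ll K^CT^{\iota-1/n},\qquad\sum_{\ell\in\mathcal L}R_\ell\ll K^CT^\iota. \tag{7}$$

*Step 2: choosing a line.* Let $Y^0\subsetneq X_j$ be closed. Define $Y^{k+1}$ to be the closed set of points all of whose lines lie in $Y^k$. Any two points are joined by a chain of lines of bounded length, so $Y^k$ is eventually empty. This construction commutes with reduction modulo all but finitely many primes. We ignore any fixed finite set of primes, which changes only the constants.

Suppose that $z$ is $K$-round, has height at most $T$, and lies in $Y^0$ modulo a squarefree integer $m$. For each $p\mid m$, there is a $k$ with $z\in Y^k\smallsetminus Y^{k+1}$ modulo $p$.

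A line through $z$ is given by a vector of $z^\vee$ together with, if $j=n-1$, a vector of $z^\perp/z$. The condition that the line lies in $Y^k$ modulo $p$ imposes a nonzero equation of bounded degree on these vectors. Therefore some choice of vectors with bounded coordinates $(1,*,\dots,*)$ in the short bases gives a line not contained in $Y^k$ modulo $p$. All these lines belong to $\mathcal L$.

By the pigeonhole principle, a single $k$ and a single line $\ell\in\mathcal L$ work for every prime factor of some $m'\mid m$ with $m'\ge m^c$. Modulo each such prime, $\ell\cap Y^k$ has $O(1)$ points. So a given triple $(k,\ell,m')$ accounts for
$$O_\epsilon\bigl(m'^\epsilon(1+R_\ell/m')\bigr) \tag{8}$$
points $z$.

*Step 3: proof of (a).* Fix a squarefree $m\le T$, and take $K$ to be a small power of $m$. Then (7) and (8) give
$$\#\{z\in X_j(\mathbb Q):\mathrm{ht}(z)\le T,\ z\in Y^0\bmod m\}\ll T^\iota m^{-c}. \tag{9}$$
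Taking $m$ to be a prime in $[T/2,T]$ proves (a), and also its analogue for $X_{n-1}$.

*Step 4: proof of (b).* Take $j=n$ and let $Y^0$ be the projectivization of $Y$. Lines are parametrized by $X_{n-1}$, and those meeting $Y^0$ form a proper closed subset $Y'\subset X_{n-1}$.

Let $M\le T$. We bound the number of $K$-round $z$ with $r_Y(z)>M$ by applying Step 2 with $m=r_Y(z)$. Lines in $Y'(\mathbb Q)$ contribute $O(K^CT^{n+1-c})$ by Step 3. For any other line, $m'$ divides $r_{Y'}(\ell)$, and $m'\ge M^c$.

By (7) and the divisor bound, the following parts of the sum of (8) are $O(K^CT^{n+1-c})$: the summand $1$, the lines of height at most $T^{1/2}$, and the moduli $m'>T^{1/2}$. For the rest, apply (9) on $X_{n-1}$ in dyadic ranges of height. This gives
$$\ll K^CT^{n+1}\sum_{m'\ge M^c}m'^{\,\epsilon-1-c}.$$

Taking $K$ to be a small power of $M$, we conclude that $O(T^{n+1}M^{-c})$ points have $r_Y(z)>M$. Since $r_Y(z)\ll T^C$, part (b) follows. $\square$

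The same argument, in simpler form, gives
$$\sum_{\|F\|\le T,\ \Delta(F)\ne0}r(F)^\epsilon\ll T^{n+1}. \tag{10}$$
For this, use the lines in $B$ parallel to a fixed vector outside $Y_0$. None of them lies in $Y_0$ modulo a large prime, and those meeting $Y_0$ lie on a hypersurface. Step 4 then applies with $R_\ell=T$.

## 5. The average size of $\mathrm{Sel}_2(J_F)$

### 5.1. Counting orbits

Choose a gauge form $d\gamma$ on $G_\eta$. Away from $\Delta=0$, the ratio $dx/(d\gamma\wedge dF)$ descends to a unit on $B\smallsetminus\{\Delta=0\}$ that is homogeneous of degree $0$. Since $\Delta$ is geometrically irreducible, this ratio is constant, and we scale $d\gamma$ to make it $1$. Writing $O_v(x)=\int_{G_\eta(\mathbb Q_v)}\phi_v(\gamma^{-1}x)\,d\gamma$, we obtain
$$\int\phi_v\,dx=\int_{B(\mathbb Q_v)}\frac1{|J_F[2](\mathbb Q_v)|}\sum_{\text{orbits }x\text{ above }F}O_v(x)\;dF. \tag{11}$$

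Suppose that $p\notin S_0$ and that $\eta$ is trivial at $p$. Identify $(G_\eta,\hat X_\eta)$ with the split model over $\mathbb Q_p$, integrally for almost all $p$. The *standard function* is $\phi_p=1_{\hat X(\mathbb Z_p)}/\mathrm{vol}\,G(\mathbb Z_p)$. It satisfies $O_p\ge1$ on orbits with an integral point. The formulas for $\#G(\mathbb F_p)$ and $\#X(\mathbb F_p)=\prod_{i=1}^n(p^i+1)$ give $\int\phi_p\,dx=1+O(p^{-2})$.

For a test function $\phi$, set
$$I_T(\phi)=\sum_x\frac{O_\infty(x/T)\prod_pO_p(x)}{|J_{\pi(x)}[2](\mathbb Q)|},$$
where $x$ runs over the $G_\eta(\mathbb Q)$-orbits with $\Delta(\pi(x))\ne0$ and $\mathcal U_x(\mathbb Q)=\varnothing$.

**Proposition 5.1.** *We have $\limsup T^{-n-1}I_T(\phi)\le4\int\phi$. If $\eta$ is trivial, then for some $\epsilon>0$ the sum remains $O(T^{n+1})$ when each orbit is weighted by $r(\pi(x))^\epsilon$.*

*Proof.* We have $I_T(\phi)=\int_{[G_\eta]}\sum_x\phi(\gamma^{-1}x/T)\,d\gamma$, where $x$ now runs over points rather than orbits.

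By reduction theory, $[G_\eta]$ is covered by a Siegel set of elements $\gamma=a\omega$. Here $a$ lies in the positive chamber of $\mathbb T(\mathbb R)^0$, $\omega$ lies in a compact set, and the measure in $a$ is $O(\delta(a)^{-1}d^\times a)$.

For a suitable lattice $\mathcal M$, the integrand is $O(\#\mathcal N'(a,CT))$. So Proposition 4.2 supplies the integrable majorant $e^{-2t_1}d^\times a$. The first claim follows from Proposition 4.1 and Fatou's lemma, because inner forms of $\mathrm{PSO}_n$ have Tamagawa number $4$.

For the second claim, let $\epsilon_0$ be given by Proposition 4.3(b) for $Y=\pi^{-1}(Y_0)$, which applies by Lemma 3.4. Points of $\mathcal N(a,T)$ have norm $O(Te^{nt_1})$. By Hölder's inequality,
$$\sum_{x\in\mathcal N'(a,T)}r(\pi(x))^{\epsilon_0/k}\ll T^{n+1}\bigl(\delta(a)e^{-2t_1}\bigr)^{1-1/k}e^{n(n+1)t_1/k}.$$
For large $k$, this is $O(T^{n+1}\delta(a)e^{-t_1})$. $\square$

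### 5.2. Discarding degenerate forms

Let $S\supset S_0$ be finite and let $\theta>0$. Call $F$ with $\|F\|\le T$ *good* if it has no exceptional prime outside $S$, if $|\Delta(F/T)|\ge\theta$, and if $|\Delta(F)|_p\ge\theta$ for all primes $p\in S$.

**Proposition 5.2.** *Let $\varepsilon>0$. For every sufficiently large $S$, there is a $\theta>0$ such that, for large $T$, the sum of $|\mathrm{Sel}_2(J_F)|$ over the forms that are not good is at most $\varepsilon T^{n+1}$.*

*Proof.* Let $\mathrm{Sel}^0(F)$ be the subgroup of classes that are trivial at $S_0$ and at all exceptional primes. Since $|L_p(F)|\le4^g$ for odd $p$, we have
$$|\mathrm{Sel}_2(J_F)|\ll_\epsilon r(F)^\epsilon\,|\mathrm{Sel}^0(F)|. \tag{12}$$

For $\xi\in\mathrm{Sel}^0(F)$, the class $\eta(\xi)$ is everywhere locally trivial by Lemma 3.3. It is therefore trivial, by the Hasse principle for adjoint groups [PlR, Theorem 6.22].

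Take $\phi_p$ to be standard outside $S_0$. At the places of $S_0$, choose $\phi_v$ so that $O_v\ge1$ on the compact set $\sigma(B(\mathbb Z_p))$, or on $\sigma(\{\|F\|\le1\})$ if $v=\infty$. By continuity in $T$, the points $\sigma(F)/T$ and $\sigma(F/T)$ lie in the same real orbit. Hence every nonzero $\xi\in\mathrm{Sel}^0(F)$ contributes at least $4^{-g}$ to $I_T(\phi)$.

Proposition 5.1, together with (10) and (12), now gives $\sum_F r(F)^\epsilon|\mathrm{Sel}_2(J_F)|\ll T^{n+1}$ for some $\epsilon>0$. So the forms with an exceptional prime greater than $M$ contribute $O(M^{-\epsilon}T^{n+1})$.

For the remaining forms, $r(F)=O_S(1)$. For each $v\in S$ in turn, multiply $\phi_v$ by a cutoff function that equals $1$ where $|\Delta|_v\le\theta$ and vanishes where $|\Delta|_v\ge2\theta$. The integral of the new test function tends to $0$ with $\theta$. So does the density of the forms concerned, which accounts for the trivial class. Proposition 5.1 and (12) finish the proof. $\square$

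### 5.3. Computing the local volumes

Let $\mathcal P$ be a finite set of primes outside $S_0$, and let $\rho_p$ be the proportion of irreducible forms in $B(\mathbb F_p)$. Then $\rho_p\to1/n$ as $p\to\infty$. If $F\bmod p$ is irreducible, then Frobenius is an $n$-cycle. Since $d$ is even, this gives $|J_F[2](\mathbb Q_p)|=|L_p(F)|=2$.

Let $\mathrm{Sel}^{\mathcal P}(F)$ consist of the Selmer classes that vanish at each $p\in\mathcal P$ for which $F\bmod p$ is irreducible. Theorem 1.1 is the case $\mathcal P=\varnothing$ of the following result.

**Theorem 5.3.** *The average of $|\mathrm{Sel}^{\mathcal P}(F)|-1$ is at most $2\prod_{p\in\mathcal P}(1-\rho_p/2)$.*

*Proof.* Choose $S\supset S_0\cup\mathcal P$ and $\theta$ as in Proposition 5.2. Let $L_v'(F)$ denote the local conditions defining $\mathrm{Sel}^{\mathcal P}$. Let $\mathcal V$ be the volume of the unit ball, so that the number of forms is asymptotic to $\mathcal VT^{n+1}$.

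For $p\in S$, let $\psi_p$ be the characteristic function of $\{F\in B(\mathbb Z_p):|\Delta|_p\ge\theta\}$. Let $\psi_\infty$ be a continuous majorant of the characteristic function of $\{\|F\|\le1,\ |\Delta|\ge\theta\}$. We choose it with compact support away from $\Delta=0$ and with integral at most $(1+\varepsilon)\mathcal V$.

If $F$ is good and $\xi$ is a Selmer class, then $\eta(\xi)$ is trivial outside $S$ by Lemma 3.3. By the Hasse principle, the classes $\eta$ that are trivial outside $S$ inject into the finite set $\prod_{v\in S}H^1(\mathbb Q_v,G)$. They also satisfy
$$\sum_{v\in S}\mathrm{inv}_v\,\beta(\eta)=0. \tag{13}$$

For each such $\eta$, take $\phi_{\eta,p}$ to be standard outside $S$. For $v\in S$, choose $\phi_{\eta,v}$ so that $O_v(x)=\psi_v(\pi(x))$ if the class of $x$ lies in $L'_v(\pi(x))$, and $O_v(x)=0$ otherwise. Such a function exists by a partition of unity, since $\pi$ is a submersion away from $\Delta=0$ and $L_v'$ is locally constant.

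Positive real scaling preserves classes and local conditions at infinity. Therefore
$$\sum_{F\text{ good}}\frac{|\mathrm{Sel}^{\mathcal P}(F)|-1}{|J_F[2](\mathbb Q)|}\le\sum_\eta I_T(\phi_\eta). \tag{14}$$

Fix $(F_v)_{v\in S}$. By Lemma 3.1(c), condition (13) becomes $\sum_v\mathrm{inv}_v(\xi_v\cup w_{F_v})=0$ on $\prod_{v\in S}L_v'(F_v)$. By Lemma 3.2, exactly half of the tuples satisfy it. So (11), (2), and the product formula give
$$\sum_\eta\prod_{v\in S}\int\phi_{\eta,v}\le\frac12\prod_{v\in S}\int\psi_v(F)\frac{|L'_v(F)|}{|J_F[2](\mathbb Q_v)|}\,dF\le\frac{(1+\varepsilon)\mathcal V}2\prod_{p\in\mathcal P}\Bigl(1-\frac{\rho_p}2\Bigr).$$
The product of the remaining local integrals tends to $1$ as $S$ grows. Proposition 5.1 thus gives the asserted bound for the left side of (14).

It remains to remove the denominator. If $J_F[2](\mathbb Q)\ne0$, then $F\bmod p$ never has factorization type $(n-1,1)$ for $p\notin S_0$. Impose this restriction in $\psi_p$ for $p\in S\smallsetminus S_0$. The same computation then shows that the contribution of these forms tends to $0$ as $S$ grows. $\square$

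## 6. Jacobians with trivial Mordell–Weil group

### 6.1. Proof of Theorem 1.4

Forms with a large exceptional prime are handled by (10). For the others, we adapt the method of [BSW1], which lifts a square factor of the discriminant to a distinguished orbit. By Hilbert irreducibility, we may assume that $F$ has Galois group $S_n$. Then $M_F/\mu_2$ has no nonzero rational point, so each $x\in G(\mathbb Q)\sigma(F)$ has a unique $U_x\in\mathcal U_x(\mathbb Q)$.

Call an integral pair $(x,U)$ *degenerate at $\ell$* if the reductions of $\Lambda_x$ and $E\otimes U$ modulo $\ell$ share a nonzero pure tensor.

**Lemma 6.1.** *If $\ell\notin S_0$ is not exceptional and $\ell^2\mid\Delta(F)$, then some $G(\mathbb Q_\ell)$-translate of $(\sigma(F),U_0)$ is integral and degenerate at $\ell$.*

*Proof.* Write $F=f_0f$ with $f_0$ a unit and $f\in\mathbb Z_\ell[z]$ monic. Modulo $\ell$, the polynomial $f$ has a single double root, which is a simple root of $f'$. By Hensel's lemma, we may translate so that $f'(0)=0$ and the double root is $0$. Then $\ell^2\mid f(0)$.

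Give $\mathbb Q_\ell[z]/(f)$ the form $(u,u')=$ the coefficient of $z^{n-1}$ in $uu'$. Put $e=(f(z)-f(0))/(\ell z)$. Then $ze=-f(0)/\ell$, and
$$(e,\ell)=1,\qquad (e,z^i)=0\ \ (1\le i\le n-1),\qquad (e,e)=f'(0)/\ell^2=0.$$
So the lattice with basis $\ell,z,\dots,z^{n-2},e$ is unimodular and split, and it is stable under multiplication by $z$.

The subspace $U=\langle\ell,z,\dots,z^g\rangle$ lies in $\mathcal U_x$ for the resulting integral point $x$. The basis vector $\ell$ reduces to an eigenvector, so $(x,U)$ is degenerate. After applying an integral reflection, we may assume that $U$ lies in the same ruling as $U_0$. By Lemma 2.1, $G$ acts simply transitively on such pairs above $F$, so the pair is a $G(\mathbb Q_\ell)$-translate of $(\sigma(F),U_0)$. $\square$

Take $\phi$ as in Proposition 5.2. By the lemma, the number of forms to be counted is at most
$$\int_{[G]}\sum_x\phi(\gamma^{-1}x/T)\,d\gamma,$$
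where $x$ runs over the points described above for which $\gamma_\ell^{-1}(x,U_x)$ is degenerate at some $\ell>M$. Write $\gamma=a\omega$ in the Siegel set. For large $M$ we have $\omega_\ell\in G(\mathbb Z_\ell)$, so $(x,U_x)$ is itself degenerate at $\ell$.

*Case 1: $U_x\ne U_a$.* The points with $\mathcal U_x(\mathbb Q)\neq\varnothing$ form a thin set, because each component of the cover $\{(x,U)\}\to\hat X$ has degree at least $|J_F[2]|>1$. By §4.1, Proposition 4.2, and dominated convergence, they contribute $o(T^{n+1})$.

*Case 2: $U_x=U_a$.* Put $s=t_1-t_d$ and $Z=Te^{-2t_1}$. Let $U_a^-$ be the sum of the negative eigenspaces, and let $x^\flat$ be the component of $x$ in
$$\wedge^{d-1}(E\otimes U_a)\otimes\wedge^{d+1}(E\otimes U_a^-).$$
All weights on this space are $-2t_1+O(s)$. Hence $\|x^\flat\|\ll Ze^{Cs}$, and $Te^\mu\ge Ze^{-Cs}$ in the notation of (5).

Let $D$ be the closed cone of tensors $k\otimes k'$ in this space for which $k$ is the Plücker vector of a subspace containing a nonzero pure tensor. It is defined over $\mathbb Q$. By Lemma 2.1(b), $x^\flat\notin D$. Degeneracy implies that $x^\flat\in D$ modulo $\ell$; this includes the case in which the intersection jumps in dimension, when $x^\flat\equiv0$. So $\ell$ divides a nonzero value at $x^\flat$ of one of finitely many fixed polynomials. Therefore $Z\gg M^ce^{-Cs}$.

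The Schubert cells that occur are proper subvarieties of $X$. By Proposition 4.3(a), (5), and (6), the integrand with respect to $d^\times a$ is
$$\ll T^{n+1}e^{-2s}(Ze^{-Cs})^{-\kappa'}$$
for every sufficiently small $\kappa'>0$. Sum first over dyadic $Z\gg M^ce^{-Cs}$, and then over unit ranges of the differences $t_1-t_i$. The total is $O(T^{n+1}M^{-c\kappa'})$, which proves Theorem 1.4. $\square$

### 6.2. Proof of Theorem 1.3

We combine Theorem 5.3 with the twisting argument of Mazur and Rubin [MR]. Fix distinct primes $p_1,p_2\notin S_0$. For a finite set $S\supset S_0\cup\{p_1,p_2\}$, let $\mathcal F(S,r)$ be the set of $F$ satisfying the following conditions:

- $p_i\mid F$ and $p_i\nmid\Delta(F/p_i)$ for $i=1,2$;
- $\ell^2\nmid\Delta(F)$ for all $\ell\notin S$;
- $\dim\mathrm{Sel}_2(J_F)\le r$.

By Theorems 1.1 and 1.4, this set has positive lower density for some $S$ and $r$. Suppose that $r\ge1$. We show that $\mathcal F(S',r-1)$ has positive lower density for some $S'$.

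Let $\mathcal P$ be a large finite set of primes outside $S$ that are squares in $\mathbb Q_v$ for all $v\in S$. By Theorem 5.3, the forms $F\in\mathcal F(S,r)$ with $\mathrm{Sel}^{\mathcal P}(F)=0$ still have positive lower density. Take such a form with $\mathrm{Sel}_2(J_F)\ne0$. There is then a prime $p\in\mathcal P$ such that $F\bmod p$ is irreducible and $\mathrm{Sel}_2(J_F)$ surjects onto $L_p(F)\simeq\mathbb Z/2$.

We compare the local conditions for $J_F$ and its twist $J_{pF}$.

- At $v\in S$ they agree, since the twist is locally trivial.
- At $\ell\notin S\cup\{p\}$, both curves have regular models with geometrically integral special fiber. So both Néron models have connected fibers, and both conditions equal the unramified subgroup.
- At $p$, the group $L_p(F)$ is unramified. Inertia acts on $J_{pF}[4]$ through $\pm1$, nontrivially. So $L_p(pF)$ is generated by the image of the rational point of order $2$, and that class is ramified. Thus $L_p(F)\cap L_p(pF)=0$.

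By reciprocity, any class in $\mathrm{Sel}_2(J_{pF})$ is orthogonal at $p$ to $L_p(F)$. Since $L_p(F)$ is its own annihilator, the class vanishes at $p$. It follows that $\mathrm{Sel}_2(J_{pF})$ is the kernel of $\mathrm{Sel}_2(J_F)\to L_p(F)$, and so $pF\in\mathcal F(S\cup\mathcal P,r-1)$.

Forms with trivial Selmer group already lie in this set. Since $\mathcal P$ is finite, the set has positive lower density. By induction we reach $r=0$.

For $F\in\mathcal F(S,0)$, the group $J_F(\mathbb Q)$ is finite of odd order. An element of inertia at $p_i$ acts as $-1$ on the prime-to-$p_i$ torsion, for $i=1,2$. Hence $J_F(\mathbb Q)=0$.

Finally, $\mathrm{Pic}^1_{C_F}(\mathbb Q)=\varnothing$ by the proof of Lemma 3.2, so every rational divisor has class $kh$ for some $k$. If $k$ were odd, then subtracting line sections would give a rational divisor in the class $h$. There would then be an effective one, which is a fiber above a rational point of $Q$. So $k$ is even, and all degrees are divisible by $4$. For $k\le g$, every member of $|kh|$ is pulled back from $Q$, which gives the last assertion. $\square$

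## References

[Bh] M. Bhargava, *The geometric sieve and the density of squarefree values of invariant polynomials*, arXiv:1402.0031.

[BG] M. Bhargava and B. Gross, *The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point*, in Automorphic Representations and L-functions, Tata Inst., 2013.

[BS] M. Bhargava and A. Shankar, *Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves*, Ann. of Math. 181 (2015).

[BSS] M. Bhargava, A. Shankar, and A. Swaminathan, *The second moment of the size of the 2-Selmer group of elliptic curves*, arXiv preprint, 2021.

[BSW1] M. Bhargava, A. Shankar, and X. Wang, *Squarefree values of polynomial discriminants I*, Invent. Math. 228 (2022).

[BSW2] M. Bhargava, A. Shankar, and X. Wang, *Squarefree values of polynomial discriminants II*, arXiv:2207.05592.

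[BSW3] M. Bhargava, A. Shankar, and X. Wang, *Geometry-of-numbers methods over global fields II: Coregular representations*, arXiv:2604.16978.

[Ek] T. Ekedahl, *An infinite version of the Chinese remainder theorem*, Comment. Math. Univ. St. Paul. 40 (1991).

[FMT] J. Franke, Yu. Manin, and Yu. Tschinkel, *Rational points of bounded height on Fano varieties*, Invent. Math. 95 (1989).

[KM] D. Kleinbock and G. Margulis, *Bounded orbits of nonquasiunipotent flows on homogeneous spaces*, Amer. Math. Soc. Transl. 171 (1996).

[MR] B. Mazur and K. Rubin, *Ranks of twists of elliptic curves and Hilbert's tenth problem*, Invent. Math. 181 (2010).

[PlR] V. Platonov and A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[PR] B. Poonen and E. Rains, *Random maximal isotropic subspaces and Selmer groups*, J. Amer. Math. Soc. 25 (2012).

[PS] B. Poonen and E. Schaefer, *Explicit descent for Jacobians of cyclic covers of the projective line*, J. reine angew. Math. 488 (1997).

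[Se1] J.-P. Serre, *Galois Cohomology*, Springer, 1997.

[Se2] J.-P. Serre, *Topics in Galois Theory*, Jones and Bartlett, 1992.

[SW] A. Shankar and X. Wang, *Rational points on hyperelliptic curves having a marked non-Weierstrass point*, Compos. Math. 154 (2018); arXiv:1307.3531.

[Sm] A. Smith, *The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II*, arXiv:2207.05143.
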